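\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\op}{\operatorname}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\varepsilon}
\newcommand{\br}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
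\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\hG}{\widehat G}
\newcommand{\Ad}{\op{Ad}}
\newcommand{\PSL}{\op{PSL}}

\title[Quasi-isometric rigidity in infinite volume]{Quasi-isometric rigidity of locally symmetric spaces of infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the manifolds $\Ga\backslash X$ of positive injectivity radius, where $X$ is the symmetric space of a simple Lie group of higher rank. We prove that such a manifold is determined up to isometry by its quasi-isometry type, unless $\Ga$ is Zariski dense with full limit set. When $\Ga$ is Anosov, every quasi-isometry is at bounded distance from an isometry. No isomorphism of fundamental groups is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let $G_1$ and $G_2$ be connected simple real Lie groups with trivial center and of rank at least two. Let $X_1$ and $X_2$ be their symmetric spaces, with the metrics given by the Killing forms. Torsion-free discrete subgroups $\Ga_i<G_i$ define locally symmetric manifolds
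$$\cM_i=\Ga_i\backslash X_i .$$
These are isometric exactly when some isomorphism $G_1\to G_2$ carries $\Ga_1$ onto $\Ga_2$. The rigidity problem asks how little one needs to know in order to reach this conclusion.

For lattices, an isomorphism $\Ga_1\to\Ga_2$ is enough, by the theorems of Mostow and Margulis (\cite{Mo2}, \cite{Ma}). In infinite covolume it is not, since many Anosov subgroups have large deformation spaces. Canary, Oh and Zimmer \cite{COZ} proved that an isomorphism of Zariski dense discrete subgroups extends to the ambient groups if it is accompanied by an equivariant bi-Lipschitz map of limit sets. In this article we assume neither an isomorphism nor an equivariant map. We show that the large scale geometry of the quotient manifold already determines the group.

We say that $\Ga\backslash X$ has \emph{positive injectivity radius} if $d(x,\ga x)$ is bounded away from zero for $x\in X$ and $\ga\in\Ga-\{e\}$. This holds for every torsion-free Anosov subgroup (\cite{La}, \cite{GW}). Here Anosov means Anosov with respect to some proper parabolic subgroup.

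\begin{theorem}[Quasi-isometric rigidity theorem I]\label{main1}
Let $\cM_1$ and $\cM_2$ have positive injectivity radius. Suppose that $\Ga_1$ is Anosov, or that it is not Zariski dense. Then every quasi-isometry $\cM_1\to\cM_2$ is at bounded distance from a unique isometry $\cM_1\to \cM_2$.
\end{theorem}

A map $f:\cM_1\to\cM_2$ is a quasi-isometry if, for some $L\ge1$, its image is $L$-dense and
$$L^{-1}d(x,y)-L\le d(f(x),f(y))\le L\,d(x,y)+L\quad\text{for all }x,y\in\cM_1 .$$
Such a map may be discontinuous and may crush a compact set carrying the whole fundamental group. So it has no obvious lift to the universal covers. Note also that $\Ga_2$ is not assumed to be Anosov, or even finitely generated. When $\Ga_1$ and $\Ga_2$ are both trivial, Theorem \ref{main1} is the theorem of Kleiner and Leeb \cite{KL}, which was also proved by Eskin and Farb \cite{EF}. We use their theorem in the proof.

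We next turn to general Zariski dense subgroups. Such a group has a unique minimal set in the Furstenberg boundary, its limit set \cite{Be}.

\begin{theorem}[Quasi-isometric rigidity theorem II]\label{main2}
Let $\cM_1$ and $\cM_2$ have positive injectivity radius. Suppose that $\Ga_1$ is Zariski dense and that its limit set is not the whole Furstenberg boundary. If $\cM_1$ and $\cM_2$ are quasi-isometric, then they are isometric.
\end{theorem}

\begin{Rmk}
\begin{enumerate}
\item Both theorems fail in rank one: all convex cocompact hyperbolic metrics on a given surface are bi-Lipschitz equivalent. Taking products of these surfaces shows that simple cannot be replaced by semisimple.
\item The hypothesis on the limit set cannot just be dropped, because all compact manifolds are quasi-isometric. We do not know whether infinite volume suffices. Dey and Hurtado \cite{DH} constructed infinitely generated discrete subgroups with full limit set, and Theorem \ref{main2} says nothing about them.
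\item We do not treat manifolds with cusps. In the generality of Theorem \ref{main2}, we do not prove that the given quasi-isometry is at bounded distance from an isometry.
\end{enumerate}
\end{Rmk}

Hitchin representations are Anosov \cite{La}. So the Hitchin component provides a continuum of pairwise non-quasi-isometric manifolds with the same fundamental group:

\begin{cor}
Let $d\ge3$. The manifolds of two Hitchin representations into $\PSL_d(\br)$ are quasi-isometric if and only if an automorphism of $\PSL_d(\br)$ carries one image onto the other.
\end{cor}

If $\Ga_i$ lies in a cocompact lattice, then $\cM_i$ is quasi-isometric to the Schreier coset graph of $\Ga_i$ in that lattice. This gives a rigidity theorem for thin groups:

\begin{cor}
For $i=1,2$, let $\Ga_i$ be a subgroup of a torsion-free cocompact lattice of $G_i$, and let $\Ga_1$ be as in Theorem \ref{main1} or Theorem \ref{main2}. If the two Schreier graphs are quasi-isometric, then an isomorphism $G_1\to G_2$ carries $\Ga_1$ onto $\Ga_2$.
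\end{cor}

\begin{Rmk}
\begin{enumerate}
\item In finite volume the situation is the opposite. The manifold is then quasi-isometric to a Euclidean cone over a finite complex (see \cite{Le}), which retains very little of the lattice. The quasi-isometric rigidity of lattices \cite{Es} concerns word metrics, and is a different problem.
\item We know of no earlier rigidity theorem for quasi-isometries between nontrivial quotients of infinite volume in higher rank. A phenomenon of a similar kind was found by Fisher, Nguyen and van Limbeek \cite{FNL}, who recover a group action from the coarse geometry of its warped cone.
\end{enumerate}
\end{Rmk}

\subsection*{On the proofs}
The starting point is the case where one of the two groups is trivial.

\begin{prop}\label{base}
Suppose that $\cM_1$ has positive injectivity radius and is quasi-isometric to $X_2$. Then $\Ga_1$ is trivial and $X_1$ is isometric to $X_2$.
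\end{prop}

Fraczyk and Gelander \cite{FG} proved that a random walk on $\cM_1$ spends almost all of its time where the injectivity radius is large. From this we build a $\Ga_1$-invariant measurable morphism of Tits buildings, and we show that such a morphism cannot be invariant under a nontrivial element (Section \ref{s:base}).

By Proposition \ref{base} and compactness, a quasi-isometry $\cM_1\to\cM_2$ is close to a local isometry wherever the injectivity radius of $\cM_1$ is large. These local isometries could still drift slowly from place to place. In Section \ref{s:ae} we show that they do not, provided that the approximation improves along almost every closed Weyl chamber. No rate of improvement is needed. The use of shadowing and of chamber walls comes from the rigidity theory of higher rank abelian actions (see \cite{KS}). The result is a measurable relative of the local versions of Tits' theorem in \cite{Mc} and \cite{KMX}.

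It remains to control the thin part along Weyl chambers. For a general discrete group we only know of estimates on average (\cite{FG}, \cite{GMSY}), and these are too weak for our purpose. We therefore argue in stages. Once rigidity is known for a compact class of groups, the thin parts modelled on that class are as harmless as the thick part. We pass from the trivial group to subgroups of parabolic subgroups, then to all groups which are not Zariski dense, and finally to groups whose limit set is not full (Sections \ref{s:lim} and \ref{s:proof}). The last step magnifies the limit set in a singular direction, as in the proof of Margulis' factor theorem \cite[Chapter IV]{Ma}.

\section{Preliminaries}

Throughout, $G$ is a connected simple real Lie group with trivial center and of rank at least two, $X=G/K$ and $o=[K]$. We view $G$ as the identity component of $\hG=\op{Aut}(\fg)=\op{Isom}(X)$, which is a closed subset of $\op{End}(\fg)$. Give $\hG$ the left invariant Riemannian metric defined by the Killing form and the Cartan involution. Write $|g|=d(e,g)$ and $B_r=\{g\in G:|g|\le r\}$. Haar measures are denoted by $m$.

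Let $A=\exp\fa$ be a maximal split torus with $G=KA^+K$, where $A^+=\exp\fa^+$ is the closed positive chamber. Let $\Pi$ be the set of simple roots, $(\varpi_\alpha)_{\alpha\in\Pi}$ the dual basis of $\fa$, and $\mathcal W\subset K$ a set of representatives of the Weyl group containing $e$. We abbreviate $\alpha(\log a)$ to $\alpha(a)$. For non-empty $\theta\subset\Pi$, let $P_\theta=L_\theta N_\theta$ and $P_\theta^-=L_\theta N_\theta^-$ be the standard pair of opposite parabolic subgroups. Thus $P_\alpha$ is maximal, and $P=P_\Pi=MAN$ and $P^-=MAN^-$ are minimal. Since $G$ is simple, $N_\theta$ and $N_\theta^-$ generate $G$. Set
$$a_\theta=\exp\sum_{\alpha\in\theta}\varpi_\alpha\qquad\text{and}\qquad a_0=a_\Pi .$$
We often use that $a^{-1}pa$ stays bounded when $a\in A^+$ and $p$ ranges over a compact subset of $P$.

We identify $\F_\theta=G/P_\theta$ with the set of conjugates of $P_\theta$. The points of the Furstenberg boundary $\F=G/P$ are the \emph{chambers} of the Tits building, and $\hG$ acts faithfully on $\F$. The image of $\xi\in\F$ in $\F_\beta$ is its \emph{vertex} $\xi_\beta$. An \emph{$\alpha$-residue} is a fiber of the projection $\pi_\alpha:\F\to\F_{\Pi-\{\alpha\}}$. It is the sphere at infinity of a rank one symmetric space, and its stabilizer in $G$ acts through an open subgroup of the isometry group of that space.

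\subsection*{Geometric limits}
Fix $\iota>0$. Let $\cS=\cS(G)$ be the set of subgroups $\Ga<G$ with $d(x,\ga x)\ge\iota$ for all $x\in X$ and $\ga\in\Ga-\{e\}$. It is compact and metrizable in the Chabauty topology, and $G$ acts on it by $\Ga^g=g^{-1}\Ga g$. For $\Ga\in\cS$, the number of elements moving a given point by at most $r$ is bounded in terms of $r$.

\begin{theorem}[Fraczyk--Gelander \cite{FG}]\label{fg}
Let $\nu$ be an absolutely continuous, compactly supported, bi-$K$-invariant probability measure on $G$. An ergodic $\nu$-stationary probability measure on the space of discrete subgroups of $G$ is carried by the trivial group or by the conjugates of a lattice. The trivial group is a limit of conjugates of any discrete subgroup of infinite covolume.
\end{theorem}

\begin{theorem}[Kleiner--Leeb {\cite[Theorem 1.1.3]{KL}}]\label{kl}
Every quasi-isometry $X_1\to X_2$ is within distance $D$ of an isometry, where $D$ depends only on the spaces and on the quasi-isometry constant.
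\end{theorem}

To take limits of quasi-isometries, we replace them by relations. Write $d_\Ga(x,y)=d(x,\Ga y)$. An \emph{$L$-correspondence} between $\Ga_1\in\cS(G_1)$ and $\Ga_2\in\cS(G_2)$ is a closed $\Ga_1\times\Ga_2$-invariant set $\cR\subset X_1\times X_2$ which projects onto both factors and satisfies
$$d_{\Ga_2}(y,y')\le L\,d_{\Ga_1}(x,x')+L\quad\text{and}\quad d_{\Ga_1}(x,x')\le L\,d_{\Ga_2}(y,y')+L$$
for all $(x,y),(x',y')\in\cR$. Thickening and lifting the graph of a quasi-isometry $\cM_1\to\cM_2$ gives a correspondence. Conversely, a correspondence gives a quasi-isometry with controlled constant.

If $(g_1o,g_2o)\in\cR$, then $(g_1,g_2)^{-1}\cR$ is an $L$-correspondence between $\Ga_1^{g_1}$ and $\Ga_2^{g_2}$ which contains $(o,o)$. The triples $(\Ga_1,\Ga_2,\cR)$, with $\cR$ an $L$-correspondence containing $(o,o)$, form a compact space in the Chabauty topology. Indeed, $d_\Ga$ depends continuously on $\Ga$. Surjectivity of the projections passes to the limit because a bounded point of either factor has a bounded partner.

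When $G_1=G_2=G$, we say that $h\in\hG$ is \emph{$D$-close} to $\cR$ on $Y\subset X$ if $d_{\Ga_2}(hx,y)\le D$ for all $(x,y)\in\cR$ with $x\in Y$. If $h$ is $D$-close on $X$ to a limit of correspondences $\cR_n$, then it is $(D+1)$-close to $\cR_n$ on any given ball for all large $n$.

\subsection*{Pseudo-orbits}
We record two standard lemmas.

\begin{lem}\label{shadow}
There are $\e_0,\e_1,C>0$, $\lambda\in(0,1)$ and neighborhoods $\mathcal O_\theta$ of $eP_\theta$ in $\F_\theta$ with the following properties. Let $(\sigma_n)$ be a sequence in $\hG$ such that $\tau_n:=d(\sigma_{n+1},\sigma_na_\theta)\le\e_0$ for all $n$.
\begin{enumerate}
\item If the index set is $\{n\ge n_0\}$, there is a unique parabolic subgroup $\zeta$ with $\sigma_n^{-1}\zeta\in\mathcal O_\theta$ for all $n$. It satisfies $d(\sigma_n^{-1}\zeta,eP_\theta)\le C\sum_{j\ge0}\lambda^j\tau_{n+j}$.
\item If the index set is $\mathbb Z$ and $\theta=\Pi$, there is a unique coset $pMA\subset\hG$ within distance $\e_1$ of every $\sigma_n$. It satisfies $d(\sigma_n,pMA)\le C\sum_{j\in\mathbb Z}\lambda^{|j|}\tau_{n+j}$.
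\end{enumerate}
\end{lem}

\begin{proof}
In the chart $\fn_\theta^-$ of $\F_\theta$, the element $a_\theta$ is a linear contraction. So for $b$ near $e$, the element $a_\theta b$ maps the closed unit ball $\mathcal O_\theta$ into itself, is $\lambda$-Lipschitz there, and moves the origin by $O(|b|)$. The sets $\sigma_n\mathcal O_\theta$ are therefore nested and shrink to the required point $\zeta$. For (2), apply this to $a_0$ on $G/P$ and to $a_0^{-1}$ on $G/P^-$, and use that $G/MA$ is open in $G/P\times G/P^-$.
\end{proof}

\begin{lem}\label{asym}
Let $\Ga\in\cS$.
\begin{enumerate}
\item Suppose that $\sigma_n^{-1}\sigma_{n+1}$ and $(\sigma_n')^{-1}\sigma'_{n+1}$ converge to the same element of $G$ and that $d(\Ga\sigma_n,\Ga\sigma_n')\to0$. Then $d(\ga\sigma_n,\sigma_n')\to0$ for some $\ga\in\Ga$.
\item Let $h,h'\in\hG$. Suppose that $\Ga h\xi=\Ga h'\xi$ for a positive measure set of $\xi\in\F$, or that $d(\Ga hga_0^n,\Ga h'ga_0^n)\to0$ for a positive measure set of $g\in G$. Then $\Ga h=\Ga h'$.
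\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $\ga_n$ with $d(\ga_n\sigma_n,\sigma_n')\to0$. Both $\ga_n\sigma_{n+1}$ and $\ga_{n+1}\sigma_{n+1}$ are then asymptotic to $\sigma'_{n+1}$. Since $\Ga\in\cS$, we get $\ga_n=\ga_{n+1}$ for large $n$.

(2) In the second case, (1) gives $\ga$ with $(\ga hg)^{-1}h'g\in N$, so we are in the first case. As $\Ga$ is countable, a single $\ga$ satisfies $\ga h\xi=h'\xi$ on a set of positive measure. By analyticity this holds on all of $\F$, so $\ga h=h'$.
\end{proof}

\section{Quotients quasi-isometric to a symmetric space}\label{s:base}

In this section we prove Proposition \ref{base}. Let $\Ga\in\cS$, and suppose that $\Ga\backslash X$ is quasi-isometric to $X_2$. By compactness, the same is true for every group in the closure $\mathcal K$ of the conjugacy class of $\Ga$. A lattice in $\cS$ is cocompact, so $\mathcal K$ contains no lattice. By Theorem \ref{fg}, $\mathcal K$ contains the trivial group, and the Dirac mass there is the only stationary measure on $\mathcal K$. In particular $X$ is quasi-isometric to $X_2$, and by Theorem \ref{kl} we may take $X_2=X$.

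After a bounded perturbation the quasi-isometry is Borel. We regard it as a $\Ga$-invariant coarsely Lipschitz map $F:X\to X$. Theorem \ref{kl} and compactness give a constant $D$ with the following property. For every $r$ there is a neighborhood $\cU_r$ of the trivial group such that
\begin{equation}\label{loc}
\text{if }\Ga^g\in\cU_r,\text{ then }F\text{ is within }D\text{ of an isometry on }B(go,r).
\end{equation}

\subsection*{Drift along Weyl chambers}
For $y=k\exp(v)o$ with $k\in K$ and $v\in\fa^+$, put $\mu(y)=v$. Put also $\kappa_\beta(y)=kP_\beta$, which is well defined when $\beta(v)>0$. For $\beta\in\Pi$, let $V_\beta$ be a Tits representation (\cite{Ti}; see \cite[Section 3]{COZ}). It is irreducible, and its highest weight $\chi_\beta$ is a positive multiple of the fundamental weight of $\beta$. The highest weight space is a line, and all other weights are at most $\chi_\beta-\beta$ on $\fa^+$. Choose a $K$-invariant inner product for which $A$ is symmetric, and view $\F_\beta$ inside $\mathbb P(V_\beta)$.

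For a nonzero linear map $T$ from $V_\beta$ to a Euclidean space, put $f_T(go)=\log\|Tg\|$. These functions on $X$ are uniformly Lipschitz, and the identity map gives $\chi_\beta\circ\mu$. We use three standard estimates:
\begin{gather}
d(\kappa_\beta(y),\kappa_\beta(y'))\le C_r\,e^{-\beta(\mu(y))}\quad\text{if }d(y,y')\le r,\label{e1}\\
e^{f_T(y)-\chi_\beta(\mu(y))}\le\|T|_{\kappa_\beta(y)}\|+\|T\|\,e^{-\beta(\mu(y))},\label{e2}\\
\int_Kf_T(gk\exp(v)o)\,dk=f_T(go)+\chi_\beta(v)+O(1)\quad\text{for }v\in\fa^+.\label{e3}
\end{gather}
The first two follow from the singular value decomposition (cf. \cite[Appendix A]{BPS}). In \eqref{e3} the upper bound is clear. For the lower bound, let $x_\beta$ be a unit highest weight vector. The functions $k\mapsto\|Tkx_\beta\|^2$ with $\|T\|=1$ form a compact set of nonzero elements in a finite dimensional space of analytic functions. So the integrals of their logarithms are bounded below.

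Let $\Sigma$ be the finite group of linear maps of $\fa$ induced by those elements of $\hG$ which fix $o$ and normalize $\fa^+$. It permutes $\Pi$. For $\xi=kP$ with $k\in K$, write $F_\xi(v)=F(k\exp(v)o)$.

\begin{lem}\label{drift}
\begin{enumerate}
\item For almost every $\xi$ and every $u\in\fa^+$, all accumulation points of $\mu(F_\xi(tu))/t$ as $t\to\infty$ lie in the convex hull of $\Sigma u$.
\item Fix $T$ and $u\in\op{int}\fa^+$. For almost every $\xi$, we have $f_T(F_\xi(tu))=\chi_\beta(\mu(F_\xi(tu)))+o(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $u\in\op{int}\fa^+$ and a large integer $s$. Consider the random walk $g_n=b_1\cdots b_n$ whose steps have the law of $k\exp(v)k'$, where $k,k'$ are uniform in $K$ and $v$ is uniform in the unit ball about $su$. Implied constants in $O(\cdot)$ do not depend on $s$.

Take $r$ larger than the size of the steps. By Breiman's law of large numbers \cite[Chapter 3]{BQ}, almost surely every limit of the empirical measures of $(\Ga^{g_n})$ is stationary. Hence $\Ga^{g_n}\in\cU_r$ for a set of $n$ of density one. At such a time, \eqref{loc} says that $F(g_nbo)$ is within $D$ of $p\hat sbo$, both for $b=e$ and for every possible step $b$. Here $p\in G$, and $\hat s$ fixes $o$ and induces some $\varsigma_n\in\Sigma$, which we choose as a measurable function of $g_n$. By \eqref{e3},
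$$\mathbb E\big(f_T(F(g_{n+1}o))\mid g_1,\dots,g_n\big)=f_T(F(g_no))+s\chi_\beta(\varsigma_nu)+O(1).$$
At the other times put $\varsigma_n=\op{id}$. The increments are bounded, so the law of large numbers for martingales shows that, almost surely and for all large $n$,
$$f_T(F(g_no))=s\chi_\beta\Big(\sum_{j<n}\varsigma_ju\Big)+O(n).$$
The $\chi_\beta$ form a basis of $\fa^*$, so taking identity maps for $T$ gives $\mu(F(g_no))=s\sum_{j<n}\varsigma_ju+O(n)$.

The same computation without $F$ shows that the Lyapunov vector of the walk is $su+O(1)$. By the multiplicative ergodic theorem \cite{Kai}, the walk follows a regular ray sublinearly. So $d(g_no,k\exp(nsu)o)=O(n)$ for large $n$, where the chamber $\xi=kP$ has the $K$-invariant law. Thus (1), for this $u$, and (2) hold almost everywhere up to an error $O(t/s)$ at time $t$. Now let $s\to\infty$. Since $F$ is coarsely Lipschitz, (1) for a countable dense set of $u$ implies (1) for all $u\in\fa^+$.
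\end{proof}

\subsection*{The boundary map}

\begin{lem}\label{bdry}
There is a measurable map $\phi$ from a conull subset of $\F$ to $\F$ such that:
\begin{enumerate}
\item $\phi\circ\ga=\phi$ almost everywhere, for every $\ga\in\Ga$;
\item almost every pair of chambers is mapped to a pair of opposite chambers;
\item every residue is mapped into a residue.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi$ satisfy Lemma \ref{drift}(1). For regular $u$, each $\beta(\mu(F_\xi(tu)))$ grows linearly. By \eqref{e1}, $\kappa_\beta(F_\xi(tu))$ converges exponentially fast.

Suppose now that $u\in\fa^+$ is arbitrary and that $\beta(\mu(F_\xi(t_nu)))\ge ct_n$ for some $c>0$ and $t_n\to\infty$. If $u'$ is close to $u$, then $\beta\circ\mu\circ F_\xi\ge ct_n/2$ on the segment $[t_nu,t_nu']$ for large $n$. So \eqref{e1} gives
\begin{equation}\label{near}
d\big(\kappa_\beta(F_\xi(t_nu)),\kappa_\beta(F_\xi(t_nu'))\big)\to0 .
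\end{equation}
In particular, the limits in regular directions do not depend on the direction. They are the vertices of a chamber $\phi(\xi)$. Asymptotic rays stay at bounded distance and $F$ is $\Ga$-invariant, so (1) follows from \eqref{e1}.

Let $T$ be a nonzero linear form on $V_\beta$. If $T$ vanishes on $\phi(\xi)_\beta$, then the right side of \eqref{e2} decays exponentially along $F_\xi(tu)$ for regular $u$. By Lemma \ref{drift}(2), this happens only on a null set. The chambers not opposite to a given one are defined by finitely many such conditions, so (2) follows from Fubini's theorem. We also see that the law of $\phi(\xi)_\beta$ has no atoms.

For (3), put
$$\Theta_\alpha(\xi)=\Big\{\beta\in\Pi:\limsup_{t\to\infty}\tfrac1t\beta(\mu(F_\xi(t\varpi_\alpha)))>0\Big\}.$$
This set depends only on $\xi_\alpha$, and it is non-empty by Lemma \ref{drift}(1). By \eqref{near}, if $\beta\in\Theta_\alpha(\xi)$ then $\phi(\xi)_\beta$ is determined by $\xi_\alpha$.

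We claim that for $\alpha\ne\alpha'$ the set $E=\{g\in G:\beta\in\Theta_\alpha(gP)\cap\Theta_{\alpha'}(gP)\}$ is null. Suppose not. The Lie algebras of $P_\alpha$ and $P_{\alpha'}$ generate $\fg$. So a long enough product $p_1\cdots p_l$ of independent elements, uniform in small balls of $P_\alpha$ and $P_{\alpha'}$ alternately, has an absolutely continuous law. Choose $g\in E$ at random. If the balls are small enough, then with positive probability all the points $gp_1\cdots p_j$ lie in $E$. The vertex $\phi(\cdot)_\beta$ is constant along such a chain. Hence it takes equal values on a positive measure set of pairs, and its law has an atom. This contradiction proves the claim.

So for $\xi$ in a conull set, the sets $\Theta_\alpha(\xi)$ are pairwise disjoint and non-empty. If two such chambers share all but one vertex, then so do their images. Restricting $\phi$ to this conull set gives (3).
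\end{proof}

The next lemma shows that $\Ga$ is trivial, and so completes the proof of Proposition \ref{base}.

\begin{lem}
Let $\phi$ satisfy (2) and (3) of Lemma \ref{bdry}. If $\ga\in G$ and $\phi\circ\ga=\phi$ almost everywhere, then $\ga=e$.
\end{lem}

\begin{proof}
For almost every $g$, the map $\phi$ is defined on the apartment $g\mathcal WP$ and preserves opposition there. By (3), it sends minimal galleries between opposite chambers of this apartment to minimal galleries. So it maps the apartment onto an apartment, preserving gallery distance.

Fix $\alpha$ and put $\theta=\Pi-\{\alpha\}$. Let $R=P_\theta/P$, let $R^-$ be the opposite residue stabilized by $P_\theta^-$, and let $j:R\to R^-$ be the projection. This is an $L_\theta$-equivariant bijection. For $g\in G$, let $\mathscr A_g$ be the $\sigma$-algebra on $R$, modulo null sets, generated by $\xi\mapsto\phi(g\xi)$. It is a measurable function of $g$. Since $N_\theta$ fixes $R$ pointwise, this function is right $N_\theta$-invariant.

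Apply the first paragraph to the apartments $g\ell\mathcal WP$ with $\ell\in L_\theta$. For almost every $g$, the residues containing $\phi(gR)$ and $\phi(gR^-)$ are opposite, and the projection between them sends $\phi(g\xi)$ to $\phi(gj\xi)$ for almost every $\xi\in R$. So $\mathscr A_g$ is also generated by $\xi\mapsto\phi(gj\xi)$, and $g\mapsto\mathscr A_g$ is essentially right $N_\theta^-$-invariant. Hence $\mathscr A_g$ is essentially constant.

As $\mathscr A_{gp}=p^{-1}\mathscr A_g$ for $p\in P_\theta$, the constant value is $P_\theta$-invariant. It therefore comes from a closed subgroup between $P$ and $P_\theta$, and so it is trivial or full. It is not trivial, because $\phi$ is injective on almost every apartment. Thus $(\pi_\alpha,\phi)$ is injective on a conull set $\F'\subset\F$.

Now choose chambers $\xi$ and $\zeta$ at random, and let $R'$ be the $\alpha$-residue of $\zeta$. The apartments spanned by $(\zeta,\xi)$ and by $(\zeta,\ga\xi)$ have the same image under $\phi$. The neighbors of $\zeta$ in $R'$ lying in these apartments are the projections $\op{pr}_{R'}\xi$ and $\op{pr}_{R'}\ga\xi$, so these two have the same image. Each has an absolutely continuous law, and so lies in $\F'$. Hence $\op{pr}_{R'}\ga\xi=\op{pr}_{R'}\xi$ for almost every $(R',\xi)$.

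The elements of $G$ with this property form a normal subgroup. It is proper, since $\op{pr}_{R'}$ is not essentially constant. So it is trivial.
\end{proof}

\section{Rigidity of asymptotically equivariant maps}\label{s:ae}

Fix $\Ga\in\cS$, a continuous function $\Delta:G\to[0,\infty)$ and a Borel map $\Phi:G\to\Ga\backslash\hG$. We assume that $\Phi$ is \emph{asymptotically equivariant}: for all $r,\e>0$ there is $\delta(r,\e)>0$ such that
\begin{equation}\label{ae}
\Delta(g)\le\delta(r,\e),\ b\in B_r\quad\Longrightarrow\quad\Delta(gb)\le\e,\quad d(\Phi(gb),\Phi(g)b)\le\e .
\end{equation}
We call the function $\delta(r,\e)$ the \emph{modulus}. A chamber $gP$ is \emph{good} if $\Delta(ga)\to0$ as $a\to\infty$ in the closed chamber $A^+$. By \eqref{ae}, this does not depend on the representative $g$.

\begin{prop}\label{exact}
Let $\Om\subset\F$ be open and dense, and suppose that almost every chamber in $\Om$ is good. Then there is $h\in\hG$ such that, for almost every $g$ with $gP\in\Om$,
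\begin{equation}\label{conv}
\lim_{n\to\infty}d(\Phi(ga_0^n),\Ga hga_0^n)=0 .
\end{equation}
\end{prop}

\subsection*{Lifts}
Fix a basis $(Z_i)$ of $\fn^-\oplus\fn$ consisting of unit root vectors, and put $u_i(t)=\exp(tZ_i)$. These subgroups generate $G$. So there are indices $i_1,\dots,i_l$ such that, for independent $t_j$ uniform in $[-1,1]$, the law of
\begin{equation}\label{word}
u_{i_1}(t_1)\cdots u_{i_l}(t_l)
\end{equation}
dominates a positive multiple of Haar measure on $B_2$. Fix $r\ge2l+2+2|a_0|$. Let $\e>0$ be small in terms of $G$ and $\iota$, and put $\delta=\delta(r,\e)$.

Suppose that $\Delta\le\delta$ at $g$ and $g'$, and that $g^{-1}g'\in B_r$. Call lifts $\sigma,\sigma'\in\hG$ of $\Phi(g),\Phi(g')$ \emph{compatible} if $d(\sigma',\sigma g^{-1}g')\le\e$. Distinct lifts of a point are at least $\iota$ apart. So each $\sigma$ is compatible with exactly one $\sigma'$, and compatibility is symmetric and transitive on sets of diameter at most $r$. Consequently a lift can be continued along any path in $\{\Delta\le\delta\}$, and the result is invariant under homotopy. Compatible lifts remain compatible along two paths which stay within distance one of each other.

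\subsection*{The local step}

\begin{lem}\label{local}
There are $\delta_0,\eta_0>0$ and a compact set $\cN\subset N^-$, depending only on $G$, $\iota$ and the modulus, with the following property. Let $\Om'$ be a measurable set of good chambers. Suppose that $g_0\in G$ is \emph{deep} for $\Om'$, meaning that
$$g_0\bar nP\in\Om'\quad\text{and}\quad\Delta\le\delta_0\text{ on }g_0\bar nA^+$$
for all $\bar n\in\cN$ outside a set of measure at most $\eta_0$. Then there are $h\in\hG$ and a positive measure set of $g\in g_0B_1$ for which
$$gP\in\Om',\qquad d(\Phi(g),\Ga hg)\le1,\qquad\lim_{a\to\infty,\ a\in A}d(\Phi(ga),\Ga hga)=0 .$$
\end{lem}

\begin{proof}
Let
$$E=\{g\in g_0B_{l+1}:\Delta\le\delta\text{ on }gA,\text{ and }gwP\in\Om'\text{ for all }w\in\mathcal W\}.$$
Given $\eta>0$, we can choose the constants so that $m(g_0B_{l+1}-E)\le\eta$. Indeed, choose compact sets $\cN\subset N^-$ and $\mathcal P\subset P$ such that $b\mathcal W\subset\cN\mathcal P$ for all $b\in B_{l+1}$ outside a set of measure $\eta/2$. If $bw=\bar np$ and $a\in A^+$, then
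$$g_0b\,waw^{-1}=g_0\bar na\cdot(a^{-1}pa)w^{-1},$$
and the last factor is bounded. So it suffices to take $\delta_0$ and $\eta_0$ small. Note that $\Delta(ga)\to0$ as $a\to\infty$ in $A$, for every $g\in E$.

\smallskip\noindent\textbf{Step 1: each flat is shadowed by a flat.}
Choose pairwise compatible lifts $\sigma_g(e)$ of $\Phi(g)$ for $g\in E$. Continue them to lifts $\sigma_g(a)$ of $\Phi(ga)$ for $a\in A$. For each $a$, Lemma \ref{shadow}(2) attaches a coset of $MA$ to the sequence $\sigma_g(aa_0^n)$. By uniqueness, this coset is locally constant in $a$, and hence constant. We obtain $p_g\in\hG$ and $c_g:A\to MA$ with $c_g(e)=e$ and
\begin{equation}\label{flat}
d(\sigma_g(a),p_g\,a\,c_g(a))=O(\e).
\end{equation}
By \eqref{ae} and the estimate in Lemma \ref{shadow}(2), the left side tends to $0$ as $\Delta(ga)\to0$, uniformly in $g\in E$ and $a\in A$.

\smallskip\noindent\textbf{Step 2: the drift $c_g$ converges.}
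Put $I_i(g)=\{t\in[-1,1]-\{0\}:gu_i(t)\in E\}$. Let $E'$ be the set of $g\in E$ for which $0$ is a density point of every $I_i(g)$. It is conull in $E$. Fix $g\in E'$. We claim that $c_g(a)$ converges as $a\to\infty$ in $A$.

Let $\alpha$ be any root and let $Z_i\in\fg_\alpha$. Each element of the open set $N^-NMA$ is uniquely of the form $q=\exp(Y^-)\exp(Y^+)c$. Let $\mathsf y(q)$ be the $\fg_\alpha$-component of $Y^-+Y^+$. Then $\mathsf y$ is smooth, $\mathsf y(u_i(s))=sZ_i$, and $\mathsf y(cqc')=\Ad(c)\mathsf y(q)$ for $c,c'\in MA$.

Take $t\in I_i(g)$ and put $g'=gu_i(t)$. Then $g'a=ga\,u_i(s)$ with $s=te^{-\alpha(a)}$. The condition $|s|\le1$ defines a half-space of $A$ containing $e$. On this half-space $\sigma_g(a)$ and $\sigma_{g'}(a)$ are compatible. So by \eqref{flat}, the element
$$(ac_g(a))^{-1}\,p_g^{-1}p_{g'}\,ac_{g'}(a)$$
is close to $u_i(s)$ there. Put $Y_t=t^{-1}\mathsf y(p_g^{-1}p_{g'})$ and apply $\mathsf y$. We get
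\begin{equation}\label{key}
\|\Ad(c_g(a))^{-1}Y_t-Z_i\|\le\frac{\omega(a)}{|t|e^{-\alpha(a)}}\qquad\text{whenever }|t|e^{-\alpha(a)}\le1 .
\end{equation}
Here $\omega(a)=O(\e)$ does not depend on $t$, and $\omega(a)\to0$ as $a\to\infty$.

The group $MA$ acts on $\fg_\alpha$ by similarities. Since the rank is at least two, we may let $a\to\infty$ inside $\ker\alpha$. By \eqref{key}, $\Ad(c_g(a))Z_i\to Y_t\ne0$ along $\ker\alpha$. In particular $Y_t=Z_i'$ is independent of $t$.

By the density assumption there is $\rho>0$ such that, for every $a$ with $\alpha(a)\le0$, some $t\in I_i(g)$ satisfies $\rho\le|t|e^{-\alpha(a)}\le1$. Using this $t$ in \eqref{key}, we find that $\Ad(c_g(a))Z_i\to Z_i'$ as $a\to\infty$ in the whole half-space $\{\alpha\le0\}$. So $\Ad(c_g(a))|_{\fg_\alpha}$ converges to a similarity there.

The Killing form puts $\fg_\alpha$ in duality with $\fg_{-\alpha}$. So the same statement for $-\alpha$ shows that $\Ad(c_g(a))|_{\fg_\alpha}$ also converges in $\{\alpha\ge0\}$. The two limits agree, because the half-spaces share the unbounded set $\ker\alpha$. The root spaces generate $\fg$, and the claim follows.

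Put $\Psi(g)=p_g\lim c_g(a)$. Then
\begin{equation}\label{psi}
d(\sigma_g(a),\Psi(g)a)\to0\quad\text{as }a\to\infty\text{ in }A .
\end{equation}
This property characterizes $\Psi(g)$, so $\Psi$ is measurable. If every $I_i(g)$ meets $[\frac12,1]$, then \eqref{key} at $a=e$ gives $Z_i'=Z_i+O(\e)$ for all $i$. In that case $d(\Psi(g),\sigma_g(e))\le1$.

\smallskip\noindent\textbf{Step 3: $\Psi$ is a left translation.}
Let $g$ and $g'=gu$ lie in $E'$, where $u=u_i(t)$ with $|t|\le1$ and $Z_i\in\fg_\alpha$. Take $a\in\ker\alpha-\{e\}$, which commutes with $u$. Then $d(\sigma_{g'}(a^n),\sigma_g(a^n)u)\to0$ as $n\to\pm\infty$. By \eqref{psi}, the element $q=(\Psi(g)u)^{-1}\Psi(g')$ satisfies $a^{-n}qa^n\to e$ as $n\to\pm\infty$. Conjugation by $a$ is diagonalizable on $\op{End}(\fg)$, so $q=e$. Thus $\Psi(g)g^{-1}=\Psi(g')(g')^{-1}$.

Now choose $g$ uniformly in $g_0B_1$, and multiply it successively by the factors in \eqref{word}. With probability $1-O(\eta)$ the whole chain lies in $E'$. Hence $\Psi(g)g^{-1}$ takes equal values on all pairs of points of $g_0B_1$ outside a set of measure $O(\eta)$. It therefore equals a constant $h$ outside a subset of $g_0B_1$ of measure $O(\eta)$. The set of $g\in g_0B_1$ for which some $I_i(g)$ misses $[\frac12,1]$ also has measure $O(\eta)$. Taking $\eta$ small finishes the proof.
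\end{proof}

\subsection*{Propagation along residues}
Let $\xi=gP$ be good. For large $n$, take successively compatible lifts $\sigma_n$ of $\Phi(ga_0^n)$. By Lemma \ref{shadow}(1), there is a unique $\zeta\in\F$ with $\sigma_n^{-1}\zeta\to eP$. By Lemma \ref{asym}(1) and \eqref{ae}, the orbit
$$\phi(\xi)=\Ga\zeta$$
depends neither on the lifts nor on the representative $g$. If \eqref{conv} holds for $g$, then it holds for all of $gP$, and $\phi(\xi)=\Ga h\xi$.

\begin{lem}\label{res}
Let $R'$ be a residue containing at least three good chambers. There is $h'\in\hG$ such that $\phi(\xi)=\Ga h'\xi$ for every good $\xi\in R'$.
\end{lem}

\begin{proof}
Write $R'=gR$, where $R=P_\theta/P$, $\theta=\Pi-\{\alpha\}$ and $gP$ is good. Fix successively compatible lifts $\sigma_n$ of $\Phi(ga_\theta^n)$ for $n\ge n_1$.

Let $\ell\in L_\theta$ be such that $g\ell P$ is good. Then $\Delta$ is small on the quadrant $\{g\ell a_\theta^sa_0^t:s\ge s_0,\ t\ge0\}$ when $s_0$ is large. Continue a lift $\sigma(s,t)$ of $\Phi$ over this quadrant. Since $\ell$ commutes with $a_\theta$, Lemma \ref{asym}(1) lets us choose the lift so that $d(\sigma(n,0),\sigma_n\ell)\to0$. Lemma \ref{shadow}(1) attaches a chamber $\zeta_\ell$ to the sequence $j\mapsto\sigma(n,j)$, and by uniqueness it is independent of the large integer $n$. We have $\phi(g\ell P)=\Ga\zeta_\ell$. The estimate in Lemma \ref{shadow}(1) gives $\sigma(n,0)^{-1}\zeta_\ell\to eP$, that is,
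$$\sigma_n^{-1}\zeta_\ell\to\ell P .$$

Now use uniqueness in Lemma \ref{shadow}(1) for $\theta$. It shows that, for each $n$, all the chambers $\sigma_n^{-1}\zeta_\ell$ lie in a single $\alpha$-residue, and this residue tends to $R$. After multiplying $\sigma_n$ on the right by elements tending to $e$, we may assume that it equals $R$. Then $q_n=\sigma_n^{-1}\sigma_{n_1}$ lies in $P_\theta$, and $q_n(\sigma_{n_1}^{-1}\zeta_\ell)\to\ell P$. The isometry group of a rank one space acts properly on distinct triples at infinity. So $q_n|_R$ subconverges to $q|_R$ for some $q\in P_\theta$. Hence $\zeta_\ell=\sigma_{n_1}q^{-1}\ell P$, and we take $h'=\sigma_{n_1}q^{-1}g^{-1}$.
\end{proof}

\subsection*{Proof of Proposition \ref{exact}}
Let $\Om'\subset\Om$ be any positive measure set of good chambers. We first find a deep point. For large $T$ there is a bounded set $\cN'\subset N^-$ of positive measure such that $\bar nP\in\Om'$ and $\Delta(\bar na)\le\delta_0$ for all $\bar n\in\cN'$ and all $a\in A^+$ with $|a|\ge T$. The sets $a_0^n\cN a_0^{-n}$ shrink to $e$. By continuity of translation in $L^1(N^-)$,
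$$\int_{\cN'}m\{\bar n\in\cN:\bar n_0a_0^n\bar na_0^{-n}\notin\cN'\}\,d\bar n_0\to0 .$$
Since $|a_0^na|\ge|a_0^n|$ for $a\in A^+$, the point $\bar n_0a_0^n$ is deep for $\Om'$ for suitable $\bar n_0$ and $n$. Lemma \ref{local} gives $h$ such that \eqref{conv} holds on a positive measure subset of $\Om'$.

We claim that $\phi(\xi)=\Ga h\xi$ for almost every $\xi\in\Om$. Let $S$ be the set of good $\xi\in\Om$ satisfying this equation. It has positive measure. Suppose that $S$ meets a residue $R'$ in a set of positive measure, and take $h'$ from Lemma \ref{res}. Then some $\ga\in\Ga$ satisfies $\ga h=h'$ on a positive measure subset of $R'$. By analyticity this holds on all of $R'$, so $S$ contains every good chamber of $\Om\cap R'$.

Thus the distribution $1_S$ on $\Om$ is annihilated by all vector fields tangent to the fibers of one of the maps $\pi_\alpha$. These fields and their iterated brackets span $T\F$. So $\Om$ is a disjoint union of open sets $\Om_0$ and $\Om_1\ne\emptyset$, with $S=\Om_1$ up to a null set. The set $\pi_\alpha(\Om_0)\cap\pi_\alpha(\Om_1)$ is open and null, so it is empty. Since $\Om$ is dense, it follows that
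$$\Om_1\subset\pi_\alpha^{-1}\pi_\alpha(\Om_1)\subset\overline{\Om_1}.$$
Hence $\overline{\Om_1}$ is a union of $\alpha$-residues for every $\alpha$. So $\overline{\Om_1}=\F$ and $\Om_0=\emptyset$, which proves the claim.

By the claim and Lemma \ref{asym}(2), the coset $\Ga h$ does not depend on $\Om'$. So the good chambers of $\Om$ at which \eqref{conv} fails cannot form a set $\Om'$ of positive measure. \qed

\section{Geometric limits along Weyl chambers}\label{s:lim}

Consider the following subsets of $\cS$:
\begin{itemize}
\item $\cC_0$ consists of the trivial group;
\item $\cC_1$ consists of the groups fixing a point of the visual boundary of $X$;
\item $\cC_2$ consists of the groups which are not Zariski dense.
\end{itemize}
A nontrivial group in $\cS$ is infinite. So $\cC_2$ is also the set of groups in $\cS$ which preserve a proper nonzero subspace of $\fg$. All three sets are therefore compact and invariant under conjugation. Let $\cN_0\subset N^-$ be the exponential of the unit ball of $\fn^-$.

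\begin{Def}\label{escdef}
Let $\cD\subset\cS$ be invariant under conjugation by $N^-A$. We say that $\cD$ \emph{escapes to} a compact set $\cC\subset\cS$ if, for every open neighborhood $\cU$ of $\cC$, there are $C,c>0$ with
$$m\{\bar n\in\cN_0:\Ga^{\bar na}\notin\cU\}\le Ce^{-c|a|}\quad\text{for all }\Ga\in\cD\text{ and }a\in A^+ .$$
\end{Def}

\begin{prop}\label{escape}
\begin{enumerate}
\item For $\alpha\in\Pi$, the set $\{\Ga\in\cS:\Ga\subset P_\alpha^-\}$ escapes to $\cC_0$.
\item The set $\cC_2$ escapes to $\cC_1$.
\item The conjugacy class of an Anosov subgroup in $\cS$ escapes to $\cC_1$.
\end{enumerate}
\end{prop}

We begin with three observations. For $\beta\in\Pi$ and $t\ge0$, write $U=N_\beta^-$, let $U_0$ be the exponential of the unit ball of its Lie algebra, and put
$$U_t=\exp(-t\varpi_\beta)\,U_0\exp(t\varpi_\beta).$$
This set contains $\exp([-e^t,e^t]Z)$ for each unit root vector $Z\in\fn^-_\beta$.

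\smallskip
(a) \emph{Averaging.} Let $\mathcal O$ be either $U_t\subset U$ or $a^{-1}\cN_0a\subset N^-$. Let $\nu$ be a probability measure on $\mathcal O$. Suppose that a set $E$ has measure at most $\eta$ for every left translate of $\nu$. Then $m(E\cap\mathcal O)\le\eta\,m(\mathcal O\mathcal O^{-1})$ by Fubini's theorem, so $E$ has density $O(\eta)$ in $\mathcal O$. Now $a^{-1}\cN_0a$ contains $U_t$ for $t=\beta(a)$, and $\beta(a)$ is comparable to $|a|$ for some $\beta$. So, in order to prove that $\cD$ escapes to $\cC$, it suffices to show for each $\beta$ that $\{u:\Ga^u\notin\cU\}$ has density $O(e^{-ct})$ in $U_t$, uniformly in $\Ga\in\cD$.

\smallskip
(b) \emph{Polynomial orbits.} Let $G$ act on $V=\op{End}(\fg)$ by conjugation. For $z\in V$ and a unit root vector $Z$, the coordinates of $z(s)=\exp(-sZ)\cdot z$ are polynomials of bounded degree. They are monotone on boundedly many intervals, so
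\begin{equation}\label{poly}
m\{s\in\br:\|z(s)\|\le r,\ \|z'(s)\|\ge\eta\}=O(r/\eta).
\end{equation}
Suppose that $\cZ\subset V$ is compact and contains no $U$-fixed vector. At each point of $\cZ$, the derivative along some vector of a fixed root basis of $\fn_\beta^-$ is bounded below. By \eqref{poly} and (a), the set $\{u:u^{-1}\cdot z\in\cZ\}$ has density $O(e^{-t})$ in $U_t$, uniformly in $z\in V$.

\smallskip
(c) \emph{Fixed points at infinity.} Let $\Ga_n\in\cS$, $g_n\in G$ and $y_n\in X$ satisfy $d(g_no,y_n)\to\infty$. Suppose that $d(y_n,\ga_ny_n)$ is bounded whenever $\ga_n\in\Ga_n$ and $d(g_no,\ga_ng_no)$ is bounded. Then every limit of $\Ga_n^{g_n}$ fixes an accumulation point of $g_n^{-1}y_n$, and so lies in $\cC_1$.

\begin{proof}[Proof of Proposition \ref{escape}]
(1) Let $\cZ_r\subset V$ be the compact set of $g\in G$ which move $o$ by at most $r$ and move every point by at least $\iota$. The centralizer of $U$ in $G$ lies in $U$, and a unipotent element has translation length zero. So $\cZ_r$ contains no $U$-fixed vector. Given $r$, we must bound the density in $U_t$ of the set of $u$ such that $\ga^u=u^{-1}\ga u\in\cZ_r$ for some $\ga\in\Ga$.

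Put $\fu'=\fn_\alpha^-\cap\fn_\beta^-$, fix a basis of $\fu'$ consisting of unit root vectors, and let $\eta=e^{-t/2}$.

First consider those $u$ for which some $\ga^u\in\cZ_r$ satisfies $\|\Ad(\ga^u)Z-Z\|\ge\eta$, for a given basis vector $Z$. Along a line $u_0\exp(\br Z)$, only boundedly many $\ga$ can occur. To see this, note that the rays $\tau\mapsto u_0\exp(sZ)\exp(-\tau\varpi_\alpha)o$ all end at a point fixed by $\Ga$, and that their mutual distances tend to zero. Displacement functions are convex and bounded along these rays, hence non-increasing. So any finitely many of these $\ga$ move a common point by at most $r+1$, which bounds their number. By \eqref{poly}, each $\ga$ accounts for a set of measure $O(1/\eta)$ on the line. By (a), the density of these $u$ is $O(e^{-t/2})$.

For the remaining $u$, some $\ga^u\in\cZ_r$ moves the point $\fu'$ of the Grassmannian by $O(\eta)$. The stabilizer of $\fu'$ contains $P^-$, and we claim that it lies in $P_\beta^-$. It suffices to see that $\fg_\beta$ does not normalize $\fu'$. Let $\psi$ be the sum of the simple roots on the path from $\alpha$ to $\beta$ in the Dynkin diagram. Then $\fg_{-\psi}\subset\fu'$, whereas $[\fg_\beta,\fg_{-\psi}]$ is nonzero and its weight does not involve $\beta$. This proves the claim.

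The orbit of $\fu'$ is a compact submanifold. Hence $\ga^u=bp$, where $|b|=O(\eta)$ and $p\in P_\beta^-$ is bounded. Put $s=c_0t$, with $c_0>0$ a small constant. Then $b$ and $p$ remain bounded after conjugation by $\exp(s\varpi_\beta)$. So $\ga$ has bounded displacement at $u\exp(-s\varpi_\beta)o$. As $u$ ranges over a translate $u_0U_s$, this point stays in a ball of bounded radius. So only boundedly many $\ga$ occur on $u_0U_s$, and by (b) each accounts for density $O(e^{-s})$. Now apply (a).

(2) Let $\Ga\in\cC_2-\cC_1$, and let $H$ be its Zariski closure. Since $H$ lies in no proper parabolic subgroup, it is reductive. By Mostow's theorem \cite{Mo1}, $H$ is stable under the Cartan involution at some point $x$, and $Y=Hx$ is a closed convex set. Apply (c) with $y_n$ the nearest point projection of $g_no$ to this convex set. It gives $r$, depending only on $\cU$, such that $\Ga^g\notin\cU$ implies $d(go,Y)\le r$.

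Let $z\in V$ be the Killing-orthogonal projection onto the Lie algebra of $H$. It is fixed by $H$. If $d(go,Y)\le r$, then $g^{-1}\cdot z$ lies in $\cZ=\{b^{-1}\cdot z_0:d(o,bo)\le r,\ z_0\in\cZ'\}$, where $\cZ'$ is the compact set of symmetric idempotents other than $0$ and $\op{id}$. The stabilizer of a symmetric endomorphism is stable under transposition. Any conjugate of $U$ generates $G$ together with its transpose. As $G$ acts irreducibly on $\fg$, the set $\cZ$ contains no $U$-fixed vector. Now apply (b).

(3) By Kapovich and Leeb \cite{KaL}, an Anosov subgroup $\Ga$ admits a $\Ga$-equivariant coarsely Lipschitz map $\varrho:X\to\Ga$. Apply (c) with $y_n=\varrho(g_no)o$. It shows that $\{\Ga g:\Ga^g\notin\cU\}$ is a compact subset of $\Ga\backslash G$. Thickening $\cN_0$ in the direction of $P$, we get for all $g\in G$ and $a\in A^+$
$$m\{\bar n\in\cN_0:\Ga^{g\bar na}\notin\cU\}\le C\int_{\Ga\backslash G}\varphi_g(x)\psi(xa)\,dx .$$
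Here $\psi$ is the indicator function of a fixed $K$-invariant compact set, and $\varphi_g(\Ga g')=\#\{\ga\in\Ga:d(\ga g'o,go)\le r\}$ for a fixed $r$. The functions $\varphi_g$ are $K$-invariant and bounded in $L^2$. The group $\Ga$ is word hyperbolic, so it is not a cocompact lattice, and hence it has infinite covolume. Thus $L^2(\Ga\backslash G)$ has no invariant vectors. In such a representation of a simple group of higher rank, the matrix coefficients of $K$-invariant unit vectors are at most $Ce^{-c|a|}$ (\cite{Co}, \cite{Oh}). This proves (3).
\end{proof}

\subsection*{Chambers outside the limit set}

\begin{prop}\label{second}
Let $\Ga\in\cS$, and let $\La\subset\F$ be a non-empty closed $\Ga$-invariant set. For almost every $g$ with $gP\notin\La$, all limits of $\Ga^{ga}$ as $a\to\infty$ in $A^+$ lie in $\cC_2$.
\end{prop}

\begin{proof}
Fix a non-empty $\theta\subset\Pi$, and put $U=N_\theta^-$ and $R=P_\theta/P$. The map $U\times R\to UR$ is a diffeomorphism onto the preimage in $\F$ of the open cell of $\F_\theta$. Call $a_n=\exp\sum_{\alpha\in\theta}t_{n,\alpha}\varpi_\alpha$ a \emph{$\theta$-sequence} if $t_{n,\alpha}\to\infty$ for all $\alpha\in\theta$. Such elements act trivially on $R$, and $a_nua_n^{-1}\to e$ for $u\in U$. Up to subsequences and bounded errors, every divergent sequence in $A^+$ is a $\theta$-sequence for some $\theta$. So it suffices to consider these.

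For an open set $I\subset R$, put $E_I=\{g\in G:gI\cap\La\ne\emptyset\}$.

\smallskip\noindent\textbf{Claim.} For almost every $g\in E_I$, every $u\in U$ and every $\theta$-sequence $(a_n)$, there are $u_n\to u$ in $U$ with $ga_nu_na_n^{-1}\in E_I$ for large $n$.

\smallskip
Write $U=\exp(\br Z_k)\cdots\exp(\br Z_1)$ with root vectors $Z_j$. Let $E_0\subset E_I$ have finite measure. By the density theorem on the line and Egorov's theorem, there are sets $E_0\supset E_1\supset\dots\supset E_k$, with $m(E_0-E_k)$ as small as we like, such that the density of $\{s:g\exp(sZ_j)\in E_{j-1}\}$ in $[-r,r]$ tends to $1$ as $r\to0$, uniformly for $g\in E_j$. If $u=\exp(s_kZ_k)\cdots\exp(s_1Z_1)$, then
$$a_nua_n^{-1}=\exp(r_{n,k}s_kZ_k)\cdots\exp(r_{n,1}s_1Z_1)\quad\text{with }r_{n,j}\to0 .$$
Starting from $g\in E_k$, we can successively replace $s_k,\dots,s_1$ by numbers converging to them, so that the partial products lie in $E_{k-1},\dots,E_0$. This proves the claim.

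Now take $g$ with $gP\notin\La$, outside the exceptional sets of the claim for all $\theta$ and all $I$ in a countable base. Let $(a_n)$ be a $\theta$-sequence with $\Ga^{ga_n}\to H$. After passing to a subsequence, $\La_n=(ga_n)^{-1}\La$ converges in the Hausdorff topology to a non-empty $H$-invariant set $\La'$. Put $S=g^{-1}\La\cap R$, and note that $eP\notin S$. We have
\begin{equation}\label{prod}
\La'\cap UR=US .
\end{equation}
Indeed, for $u\in U$ and $\xi\in R$, we have $u\xi\in\La_n$ if and only if $ga_nua_n^{-1}\xi\in\La$. Since $\La$ is closed, this gives the inclusion $\subset$. Conversely, let $\xi\in S$ and $u\in U$. By the claim, $\La'$ meets $u\overline I$ for every basic neighborhood $I$ of $\xi$. So $u\xi\in\La'$.

If $S$ is empty, then $\La'$ lies in a proper subvariety of $\F$, so $H$ is not Zariski dense. Suppose that $S$ is not empty. Consider the points of $\La'$ each of whose neighborhoods in $\La'$ projects to a subset of $\F_\theta$ with non-empty interior. They form an $H$-invariant set, and by \eqref{prod} this set is $\overline{US}$. It is $U$-invariant and non-empty, and it omits $eP$. Its stabilizer is therefore a proper closed subgroup of $G$ containing both $U$ and $H$. The Lie algebra of this stabilizer is a proper nonzero $H$-invariant subspace of $\fg$. Hence $H\in\cC_2$.
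\end{proof}

\section{Quasi-isometric rigidity of the quotients}\label{s:proof}

\begin{Def}\label{rigid}
A set $\cC\subset\cS$ is \emph{rigid} if for every $L$ there is $D$ with the following property. Let $\cR$ be an $L$-correspondence between $\Ga_1\in\cC$ and $\Ga_2\in\cS$. Then some $h\in\hG$ is $D$-close to $\cR$ on $X$, and every element of $\hG$ which is $D'$-close to $\cR$ on $X$ for some $D'$ lies in $\Ga_2h$.
\end{Def}

Rigidity is preserved by finite unions and by adding conjugates. The set $\cC_0$ is rigid, by Proposition \ref{base}, Theorem \ref{kl} and the fact that a nontrivial isometry of $X$ has unbounded displacement.

Let $\cC$ be a compact, conjugation invariant, rigid set. Fix $L$, and take $D\ge2L+1$ as in Definition \ref{rigid}. Consider $L$-correspondences $\cR_n$ between groups $\Ga_{1,n},\Ga_{2,n}\in\cS$, and elements $g_n\in G$. A sequence $h_n\in\hG$ is \emph{adapted at $(g_n)$} if, for some $D'$, the element $h_n$ is $D'$-close to $\cR_n$ on balls about $g_no$ whose radii tend to infinity.

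\begin{lem}\label{adapt}
Suppose that $\op{dist}(\Ga_{1,n}^{g_n},\cC)\to0$. Then there is an adapted sequence with $D'=D+1$. Any two adapted sequences satisfy $d(\Ga_{2,n}h_ng_n,\Ga_{2,n}h_n'g_n)\to0$.
\end{lem}

\begin{proof}
It suffices to prove both statements along a subsequence of any given subsequence. After translating, we may assume that $g_n=e$, that $(o,o)\in\cR_n$, and that the triples converge to $(H_1,H_2,\cR)$. Then $H_1\in\cC$. An element which is $D$-close to $\cR$ gives the first statement. Two adapted sequences become bounded after left multiplication by elements of $\Ga_{2,n}$. Their limits are $D'$-close to $\cR$ on $X$ for some $D'$, so they differ by an element of $H_2$. This element is a limit of elements of $\Ga_{2,n}$, which gives the second statement.
\end{proof}

Now let $\cR$ be an $L$-correspondence between arbitrary $\Ga_1,\Ga_2\in\cS$. For $g\in G$ and $h\in\hG$, let $r(g,h)\in[0,\infty]$ be the radius of the largest open ball about $go$ on which $h$ is $(D+1)$-close to $\cR$. This function is upper semicontinuous. For fixed $g$, it is at least $1$ when $(go,hgo)\in\cR$, and it vanishes outside a set which is compact modulo $\Ga_2$. So it attains its maximum at some $h(g)$. By the selection theorem for Borel sets with $\sigma$-compact sections \cite[Theorem 18.18]{Ke}, we may take $g\mapsto h(g)$ to be Borel. Put
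$$\Delta(g)=\op{dist}(\Ga_1^g,\cC)\qquad\text{and}\qquad\Phi(g)=\Ga_2\,h(g)\,g .$$
If $\Delta(g_n)\to0$ and $(b_n)$ is bounded, then $\Delta(g_nb_n)\to0$, and both $h(g_n)$ and $h(g_nb_n)$ are adapted at $(g_nb_n)$. By Lemma \ref{adapt}, $\Phi$ is asymptotically equivariant. Since that lemma allows the correspondence to vary, the modulus depends only on $\cC$ and $L$.

\begin{prop}\label{conj}
Suppose that almost every chamber in an open dense set $\Om\subset\F$ is good for $\Delta$. Then the element $h$ given by Proposition \ref{exact} satisfies $h\Ga_1h^{-1}=\Ga_2$.
\end{prop}

\begin{proof}
Let $\ga\in G$. The set $\Om\cap\ga^{-1}\Om$ is open and non-empty. So there is a positive measure set of $g$ such that $gP$ and $\ga gP$ are good and \eqref{conv} holds for both $g$ and $\ga g$. For such $g$, put $g_n=ga_0^n$. The constant sequence $h$ is adapted both at $(g_n)$ and at $(\ga g_n)$.

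Suppose that $\ga\in\Ga_1$. Since $\cR$ is $\Ga_1$-invariant, $h\ga$ is adapted at $(g_n)$. Lemmas \ref{adapt} and \ref{asym}(2) give $\Ga_2h\ga=\Ga_2h$. So $h\ga h^{-1}\in\Ga_2$.

Suppose instead that $h\ga h^{-1}\in\Ga_2$. Then $hx$ and $h\ga x$ have the same image in $\Ga_2\backslash X$. For $x$ in a growing ball about $g_no$, this image is close to the partners of both $x$ and $\ga x$. Hence $d_{\Ga_1}(x,\ga x)$ is uniformly bounded on these balls. In other words, both $\ga$ and $e$ are adapted at $(g_n)$ for the identity correspondence between $\Ga_1$ and itself. The same two lemmas give $\ga\in\Ga_1$.
\end{proof}

\begin{prop}\label{boot}
If $\cD$ escapes to $\cC$, then $\cD$ is rigid. Moreover, for $\Ga_1\in\cD$, the element $h$ in Definition \ref{rigid} satisfies $h\Ga_1h^{-1}=\Ga_2$.
\end{prop}

\begin{proof}
Let $\Ga_1\in\cD$. Sum the estimate of Definition \ref{escdef} over a net in $A^+$, and use \eqref{ae} to pass from the net to all of $A^+$. For every $\delta'>0$, we find that
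\begin{equation}\label{unif}
m\{\bar n\in\cN_0:\Delta(g\bar na)>\delta'\text{ for some }a\in A^+\text{ with }|a|\ge T\}\to0
\end{equation}
as $T\to\infty$, uniformly in $g\in N^-A$ and in $\Ga_1\in\cD$. In particular, almost every chamber is good. Propositions \ref{exact} and \ref{conj} apply with $\Om=\F$, and give $h$ with $h\Ga_1h^{-1}=\Ga_2$. If $h'$ is $D'$-close to $\cR$ on $X$, then it is adapted at every sequence. So $h'\in\Ga_2h$, by Lemmas \ref{adapt} and \ref{asym}(2).

It remains to show that $h$ is uniformly close to $\cR$. Let $\delta_0,\eta_0,\cN$ be as in Lemma \ref{local}, and let $\Om'$ be the set of all good chambers. Fix a compact neighborhood $\cN_1$ of $e$ in the interior of $\cN_0$. For large $n$ we have $\cN_1a_0^n\cN a_0^{-n}\subset\cN_0$. Use \eqref{unif} with $\delta'=\delta_0$ and $T=|a_0^n|$, and average over $\cN_1$. We obtain $n$, depending only on $\cC$, $\cD$ and $L$, such that for every $g\in N^-A$ some point of $g\cN_1a_0^n$ is deep.

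Apply Lemma \ref{local} at this point. By Lemma \ref{asym}(2), the element of $\hG$ it provides lies in $\Ga_2h$. So there is $g'$ at uniformly bounded distance from $g$ with $d(\Phi(g'),\Ga_2hg')\le1$. Thus $h$ is $(D+2)$-close to $\cR$ at the point $g'o$. Since $N^-A$ acts transitively on $X$, these points are uniformly dense in $X$. Hence $h$ is $D''$-close to $\cR$ on $X$, where $D''$ depends only on $\cC$, $\cD$ and $L$.
\end{proof}

\subsection*{Proof of Theorems \ref{main1} and \ref{main2}}
Choose $\iota$ so that $\Ga_i\in\cS(G_i)$ for $i=1,2$. A lattice in $\cS(G_1)$ is cocompact and Zariski dense, has full limit set, and is not word hyperbolic. So in both theorems $\Ga_1$ has infinite covolume. By Theorem \ref{fg} and compactness, $X_1$ is quasi-isometric to $H\backslash X_2$ for some $H\in\cS(G_2)$. By Proposition \ref{base}, $X_1$ and $X_2$ are isometric. We may therefore take $G_1=G_2=G$.

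Every group in $\cC_1$ is conjugate into some $P_\alpha^-$. Since $\cC_0$ is rigid, Propositions \ref{escape}(1) and \ref{boot} show that $\cC_1$ is rigid. Then Propositions \ref{escape}(2), \ref{escape}(3) and \ref{boot} show that $\cC_2$ is rigid, and so is the conjugacy class of any Anosov subgroup in $\cS$. In these cases $h\Ga_1h^{-1}=\Ga_2$. So $h$ descends to an isometry $\cM_1\to\cM_2$ at bounded distance from the given quasi-isometry. It is unique because the coset $\Ga_2h$ is unique. This proves Theorem \ref{main1}.

Now let $\Ga_1$ be Zariski dense with limit set $\La\ne\F$. The topological boundary of $\La$ is closed, invariant and non-empty, so it equals $\La$ by minimality. Hence $\Om=\F-\La$ is open and dense. Take $\cC=\cC_2$, which we have just shown to be rigid. By Proposition \ref{second}, almost every chamber in $\Om$ is good. Proposition \ref{conj} gives $h\in\hG$ with $h\Ga_1h^{-1}=\Ga_2$. This proves Theorem \ref{main2}. \qed

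\begin{Rmk}
The limit set enters only through Proposition \ref{second}. So Theorem \ref{main2} holds for every $\Ga_1\in\cS$ such that, for almost every $g$, no limit of $\Ga_1^{ga}$ as $a\to\infty$ in $A^+$ is Zariski dense. We do not know whether every group of infinite covolume in $\cS$ has this property. A positive answer would be a pointwise counterpart of the theorem of Fraczyk and Gelander.
\end{Rmk}

\end{document}
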